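\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,top=2cm,right=3cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\tor}{\mathrm{tor}}

\begin{document}
\title[Quasimodularity of Virasoro blocks]{Quasimodularity of Virasoro conformal blocks at large momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Virasoro $4$-point block on the sphere and the $1$-point block on the torus have quasimodular coefficients to all orders in the inverse internal momentum, and that they satisfy the conjectured modular anomaly equation. The leading order is Zamolodchikov's asymptotic formula. One step of the proof is a $\ZZ_2$-twisted Zhu recursion for the Heisenberg algebra.
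\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The basic special functions of two-dimensional conformal field theory are the Virasoro conformal blocks. The two simplest are the $4$-point block $\cF(x)$ on the sphere and the $1$-point block on the torus. Each is a power series whose coefficients are rational functions of an internal weight $\Delta$, obtained by inverting the Gram matrices of a Verma module. (Definitions are in Section \ref{S2}.) In this paper we determine their expansions at $\Delta=\infty$ to all orders.

\medskip
Let $c$ be the central charge and $\Delta_1,\dots,\Delta_4$ the external weights. Write
\[
\Delta=\frac{c-1}{24}+\frac{P^2}{2},\qquad q=e^{\pi i\tau},\qquad x=\frac{\theta_2(\tau)^4}{\theta_3(\tau)^4}.
\]
Following Zamolodchikov \cite{Za2}, define a power series $H$ in $q$ by
\begin{equation}\label{Hdef}
\cF=(16q)^{P^2/2}\,x^{\frac{c-1}{24}-\Delta_1-\Delta_2}(1-x)^{\frac{c-1}{24}-\Delta_2-\Delta_3}\,\theta_3^{\frac{c-1}{2}-4\sum_a\Delta_a}\,H,
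\end{equation}
and expand each of its coefficients at $P=\infty$. There are three problems about this expansion, each of which has an analogue on the torus:
\begin{enumerate}
\item[(a)] Show that $H=1+O(P^{-2})$.
\item[(b)] Show that, after a normalization independent of $q$, the coefficient of $P^{-2k}$ is a quasimodular form of weight $2k$.
\item[(c)] Find these forms, and in particular their dependence on $E_2$.
\end{enumerate}

Zamolodchikov derived (a) by a semiclassical argument. It is the step that turns the known poles of $H$ into his elliptic recursion, the standard method of computing blocks. On the torus (a) is known \cite{HJS}. On the sphere we know of no complete proof.

Problems (b) and (c) come from gauge theory. By the AGT relation \cite{AGT,AFLT,Ne}, the two blocks are, up to elementary factors, the Nekrasov partition functions for $SU(2)$ with four flavours and with adjoint matter. $S$-duality predicts (b), together with a \emph{modular anomaly equation} for the dependence on $E_2$. This was found for the prepotential by Minahan, Nemeschansky and Warner \cite{MNW}, and proposed for the full partition function in \cite{HKK,BFGLP}. The prediction has been tested to high order, and it is supported by semiclassical calculations and by the asymptotics of the crossing kernel \cite{KT,GMM,DDR}. As far as we know it has not been proved for general $c$ on either surface. The rigorous work in \cite{GRSS,DGP} concerns different questions, namely convergence in $q$ and the limit $c\to\infty$.

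\medskip
We solve all three problems, for arbitrary complex parameters. On the sphere the result is as follows.

\begin{thm}\label{main}
Put $\alpha=2\sum_a\Delta_a-\frac{c+1}{4}$. There is a unique series $\nu(P)\in1+P^{-2}\CC[[P^{-2}]]$ such that
\[
\nu(P)\,H=1+\sum_{k\geq1}Z_k(\tau)P^{-2k}
\]
with $Z_k$ a quasimodular form of weight $2k$ on $\Gamma(2)$. The series $\cZ=P^{\alpha}\nu(P)H$ satisfies
\begin{equation}\label{heat}
\frac{\partial\cZ}{\partial E_2}=\frac{\partial^2\cZ}{\partial P^2}.
\end{equation}
\end{thm}

Theorem \ref{thmformula} expresses $Z_k$ as a finite sum over involutions of products of level $2$ Eisenstein series. The torus is treated in Theorem \ref{thmtorus}. We deduce the elliptic recursion (Corollary \ref{correc}), and the statement of \cite{GMM,BFGLP} that crossing acts on the expansion as a Fourier transform (Corollary \ref{corcross}). All expansions are formal. We make no claim about asymptotics in $P$ at a fixed value of $q$, and we do not identify $\nu$ with the one-loop factor of gauge theory.

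\medskip
One step of the proof parallels the computation by Mason and Mertens \cite{MM} of $1$-point functions for the symmetrized Heisenberg algebra. They observed that when a mode is odd under an involution, Zhu's argument \cite{Z} produces a factor $1+q^n$ in place of $1-q^n$. The resulting recursion is solved by sums over involutions with level $2$ Eisenstein series. We obtain sums of the same kind on the quotient of a torus by $u\mapsto-u$, which is a sphere with four marked points.

To do so we must express a Virasoro block through a free boson in a way that respects the involution. The usual free field formula for the Virasoro state does this only when $c=1$. Our main observation is that, once $P^{-1}$ is adjoined, a symmetric Virasoro state exists for every $c$ (Proposition \ref{propS}). The four primary fields then become states in the twisted Heisenberg module.

Several ingredients have precedents. The passage to the quotient of the torus is the ``pillow'' of Maldacena, Simmons-Duffin and Zhiboedov \cite{MSZ}, for which we supply a proof. The case $c=1$, $\Delta_a=1/16$ is Zamolodchikov's solution of the Ashkin--Teller model \cite{Za3}. The automorphism $g$ in Section \ref{Ssym} is a version of the Liouville reflection operator, whose expansion at large momentum appears in \cite{MO}. Dressed twist fields occur in \cite{KO}, and Lemma \ref{lemairy} is the existence argument for Airy structures \cite{KS}.

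\medskip
Section \ref{S2} fixes notation, and Section \ref{Spillow} moves the block to the pillow. Section \ref{Storus} treats the torus, where untwisted Zhu theory suffices. The symmetric Virasoro state is constructed in Section \ref{Ssym}, and the twisted reduction and recursion are proved in Section \ref{Stw}. The results on the $4$-point block follow in Section \ref{Scalc}.

\section{Notation and Background}\label{S2}

\subsection{Modular forms and elliptic functions}
Recall that $q=e^{\pi i\tau}$. We put
\[
\eta=q^{1/12}\prod_{n\geq1}(1-q^{2n}),\qquad E_2=-\frac1{12}+2\sum_{n\geq1}\sigma_1(n)q^{2n}.
\]
The quasimodular forms on $\Gamma(2)$ make up the polynomial ring $\CC[E_2,\theta_2^4,\theta_4^4]$, with generators of weight $2$. This gives $\partial/\partial E_2$ its meaning.

Let $\wp$ be the Weierstrass function of the lattice $\Omega=2\pi i(\ZZ+\tau\ZZ)$. Set
\[
W(u)=\wp(u)+E_2,\qquad W_0(u)=\frac{1}{4\sinh^2(u/2)}=\sum_{n\geq1}ne^{-nu}\quad(\Re u>0).
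\]
Then
\begin{equation}\label{Wexp}
\begin{aligned}
W(u)&=W_0(u)+\sum_{n\geq1}\frac{nq^{2n}}{1-q^{2n}}(e^{nu}+e^{-nu}),\\
W(u-\pi i\tau)&=\sum_{n\geq1}\frac{nq^{n}}{1-q^{2n}}(e^{nu}+e^{-nu}).
\end{aligned}
\end{equation}
For $\omega\in\frac12\Omega$ and even $k\geq2$, let $W_k^\omega$ be the coefficient of $u^{k-2}$ in $W(\omega+u)$. Then
\begin{equation}\label{Wmod}
W_k^\omega-\delta_{k,2}E_2\ \text{ is a modular form of weight $k$ on $\Gamma(2)$.}
\end{equation}

We label the half-periods by $\omega_1=\pi i$, $\omega_2=0$, $\omega_3=-\pi i\tau$, $\omega_4=\pi i-\pi i\tau$. Let $z(u)$ be the even elliptic function of degree $2$ that maps them to $0,x,1,\infty$ respectively. With $\zeta=e^u$,
\begin{equation}\label{zprod}
z=4q(1+O(q))\,(\zeta+2+\zeta^{-1})\prod_{n\geq1}\left(\frac{(1+q^{2n}\zeta)(1+q^{2n}\zeta^{-1})}{(1+q^{2n-1}\zeta)(1+q^{2n-1}\zeta^{-1})}\right)^2,
\end{equation}
where the factor $1+O(q)$ does not depend on $u$. Write $D=q\,d/dq$ and $\vartheta=\theta_3^4$. We use the classical identities
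\begin{equation}\label{classical}
\begin{gathered}
z'(u)^2=\vartheta\,z(z-x)(1-z),\qquad Dx=\vartheta\,x(1-x),\qquad \theta_3^{12}x(1-x)=16\eta^{12},\\
12\wp(\omega_1)=\vartheta(x-2),\qquad12\wp(\omega_3)=\vartheta(1+x),\qquad12\wp(\omega_4)=\vartheta(1-2x),\\
D\log\theta_3=-E_2-\wp(\omega_4).
\end{gathered}
\end{equation}

\subsection{Virasoro conformal blocks}
Fix complex numbers $c,\Delta_0,\dots,\Delta_4$ and let $\KK=\CC(\Delta)$. Let $V$ be the Verma module over $\KK$ with central charge $c$ and highest weight vector $v_\Delta$. It is irreducible. It carries the nondegenerate symmetric form with $(v_\Delta,v_\Delta)=1$ for which $L_n$ is adjoint to $L_{-n}$. Let $N=L_0-\Delta$, and let $\overline V$ be the direct product of the eigenspaces of $N$.

There is a unique $\varphi=v_\Delta+\cdots\in\overline V$ such that
\begin{equation}\label{phidef}
L_n\varphi=(L_0+n\Delta_2-\Delta_1)\varphi\qquad(n\geq1).
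\end{equation}
Define $\varphi'$ in the same way, with $(\Delta_4,\Delta_3)$ in place of $(\Delta_1,\Delta_2)$. The \emph{$4$-point block} is
\[
\cF=x^{\Delta-\Delta_1-\Delta_2}(\varphi',x^N\varphi).
\]
Put $T(z)=\sum L_nz^{-n-2}$. The Ward identity \cite{BPZ} says that
\begin{equation}\label{Tmean}
t(z)=\frac{(\varphi',T(z)x^N\varphi)}{(\varphi',x^N\varphi)}
\end{equation}
is the expansion in $|x|<|z|<1$ of a rational function. Its only finite poles are double poles at $0,x,1$, with leading coefficients $\Delta_1,\Delta_2,\Delta_3$. It behaves like $\Delta_4z^{-2}$ at infinity, and its residue at $x$ is $\partial_x\log\cF$.

There is also a unique operator $\mathcal O\colon V\to\overline V$ with $(v_\Delta,\mathcal Ov_\Delta)=1$ and
\begin{equation}\label{Odef}
[L_n,\mathcal O]=[L_0,\mathcal O]+n\Delta_0\mathcal O\qquad(n\in\ZZ).
\end{equation}
We normalize the \emph{torus block} as $H^{\tor}=\prod_{n\geq1}(1-q^{2n})\cdot\Tr_V\mathcal Oq^{2N}$.

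\subsection{The Heisenberg algebra with a formal momentum}\label{SSheis}
Let $M$ be the Heisenberg vertex operator algebra of rank $1$, with generator $h$. We identify $M$ with $\CC[b_1,b_2,\dots]$, where $b_r=h(-r)$ has weight $r$. Thus $h=b_1$, $h(0)=0$, and $h(r)=r\partial_r$ for $r\geq1$, where $\partial_r=\partial/\partial b_r$. Let $M_k$ be the subspace of weight $k$ and $\partial$ the translation operator. Let $\theta$ be the involution $h\mapsto-h$, with eigenspaces $M^\pm$.

We extend the products $v(n)v'$ linearly and continuously to $M((P^{-1}))$, and we give $P$ weight $1$. Because $h(0)=0$, the operator
\[
\fd=\partial_P-h(1)
\]
is a derivation of all the products. By a \emph{Virasoro state} we mean an element
\[
T=\tfrac12P^2+Ph+\sum_{k\geq2}P^{2-k}T_k\qquad(T_k\in M_k)
\]
with $T(0)T=\partial T$, $T(1)T=2T$ and $T(n)T=\delta_{n,3}\,c/2$ for $n\geq2$. Choose $Q$ with $c=1-12Q^2$. The standard example is
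\[
T_Q=\tfrac12P^2+Ph+\tfrac12b_1^2+Q\,\partial h.
\]
It satisfies $\fd T_Q=0$, and $T_Q(0)=\partial$ on $M$.

Let $F=\CC[h_{-1},h_{-2},\dots]$ be the Fock space, with $[h_m,h_n]=m\delta_{m+n,0}$ and $h_0=0$. Denote its degree operator by $N$ and its completion by $\overline F$. Give it the symmetric form with $(1,1)=1$ for which $h_n$ is adjoint to $h_{-n}$. The field on the cylinder is $h(u)=\sum h_ne^{-nu}$.

The field $Y_F(v,u)$ of a monomial $v=b_{r_1}\cdots b_{r_j}$ is given by \emph{point splitting}: form $h(u+u_1)\cdots h(u+u_j)$, remove the contractions $(u_i-u_l)^{-2}$ by Wick's rule, and take the coefficient of $\prod u_i^{r_i-1}$. We say that $v$ has $\sum(r_i-1)$ derivatives. These are the fields of Zhu's square bracket formalism \cite{Z}. If $Y_F(v,u)=\sum v_ne^{-nu}$, then
\begin{equation}\label{comm}
[v_n,Y_F(v',u)]=e^{nu}\sum_{j\geq0}\frac{n^j}{j!}Y_F(v(j)v',u).
\end{equation}

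For a Virasoro state $T$, write $Y_F(T,u)=\sum L_ne^{-nu}-c/24$. By (\ref{comm}) the $L_n$ satisfy the Virasoro relations. Suppose that $T-T_Q$ has all its coefficients in $\partial M$. Then $L_0-c/24=P^2/2+N-1/24$, that is, $L_0=\Delta+N$. Since $V$ is irreducible and has the same graded dimension as $F$, we obtain an isomorphism of Virasoro modules
\begin{equation}\label{FV}
F\otimes\CC((P^{-1}))\cong V\otimes_\KK\CC((P^{-1})),\qquad1\mapsto v_\Delta.
\end{equation}

\section{Conformal blocks on a pillow}\label{Spillow}
Put $\kappa_a=4\Delta_a-c/8$, and consider the equations
\begin{equation}\label{psidef}
(L_n-L_{-n})\psi=n\bigl(\kappa_2+(-1)^n\kappa_1\bigr)\psi\qquad(n\geq1).
\end{equation}
The operators $L_n-L_{-n}$ span a Lie algebra, over whose enveloping algebra $V$ is free of rank $1$. The right side of (\ref{psidef}) defines a character of this Lie algebra. Hence there is a unique solution $\psi=v_\Delta+\cdots\in\overline V$, and uniqueness persists after extension of scalars. Define $\psi'$ in the same way, with $(\kappa_4,\kappa_3)$ in place of $(\kappa_1,\kappa_2)$.

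\begin{prop}[cf.\ \cite{MSZ}]\label{proppillow}
We have $(\psi',q^N\psi)=\prod_{n\geq1}(1-q^{2n})^{-1/2}\cdot H$.
\end{prop}

\begin{proof}
Put
\[
A=q^{\Delta-c/24}(\psi',q^N\psi),\qquad\Lambda=\theta_3^{-\sum\kappa_a}x^{\frac c{24}-\Delta_1-\Delta_2}(1-x)^{\frac c{24}-\Delta_2-\Delta_3}.
\]
By (\ref{Hdef}) and (\ref{classical}), the assertion is that $\cF=16^{\Delta-c/24}\Lambda A$. The leading terms agree, so it suffices to compare logarithmic derivatives.

\emph{Step 1: change of coordinate.} Put $p=q^{1/2}$ and $s=pe^u$. We work in $V[[p]]$ and in the ring $R=\KK[s^{\pm1}][[p]]$. Let $y\in R$ satisfy $y\equiv s\pmod p$. For a vector field $\epsilon=\epsilon(s)\partial_s$ with $\epsilon(s)\in R$, set
\[
L^y(\epsilon)=\Res_s\epsilon(s)\left(T(s)-\tfrac c{12}\{y,s\}\right),
\]
where the braces denote the Schwarzian derivative. The substitution $s\mapsto y$ is the exponential of a vector field divisible by $p$. Exponentiating the corresponding Virasoro operator gives an invertible operator $U$ on $V[[p]]$ with
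\begin{equation}\label{conj}
U^{-1}T(s)U=y'(s)^2\,T(y)+\tfrac c{12}\{y,s\}.
\end{equation}
In particular $L^y(y^{n+1}\partial_y)=UL_nU^{-1}$.

Take $y=z(u)/\sqrt x$ and $w=s+p^2/s$. By (\ref{zprod}), $y$ is $w+2p$ times an element of $1+p\KK[w][[p]]$. Hence $\KK[y][[p]]=\KK[w][[p]]$, and the points $w=-2p,\,2p$ are the points $y=0,\,\sqrt x$. Let $\mathfrak a$ be the space of vector fields in $\KK[w][[p]]\partial_w$ that vanish at both points. For $\epsilon\in\mathfrak a$, let $\chi(\epsilon)$ be $\Delta_1$ times its derivative at the first point plus $\Delta_2$ times its derivative at the second. This does not depend on the coordinate. Since $\{y,w\}\in\KK[w][[p]]$, the chain rule for the Schwarzian gives $L^y=L^w$ on $\mathfrak a$.

Consider the equations
\begin{equation}\label{inner}
L^y(\epsilon)\lambda=\chi(\epsilon)\lambda\qquad(\epsilon\in\mathfrak a)
\end{equation}
for $\lambda\in V[[p]]$. Modulo $p$ they say that $L_n\lambda=0$ for $n\geq1$. As $V$ is irreducible, a solution is determined by its component along $v_\Delta$.

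The vector fields $(y^{n+1}-x^{n/2}y)\partial_y$, $n\geq1$, span $\mathfrak a$ topologically. So (\ref{phidef}) shows that $Ux^{N/2}\varphi$ solves (\ref{inner}). The vector fields $\epsilon_n=(s^n-p^{2n}s^{-n})s\partial_s$ also span $\mathfrak a$ topologically. Using $\{w,s\}=-6p^2/(s^2-p^2)^2$ we find
\begin{gather*}
\chi(\epsilon_n)=4np^n\bigl(\Delta_2+(-1)^n\Delta_1\bigr),\\
L^w(\epsilon_n)=L_n-p^{2n}L_{-n}+\tfrac c8np^n\bigl(1+(-1)^n\bigr).
\end{gather*}
So (\ref{psidef}) shows that $p^N\psi$ solves (\ref{inner}) as well. Therefore $p^N\psi$ is proportional to $Ux^{N/2}\varphi$.

The involution $u\mapsto\omega_3-u$ inverts both $s$ and $y$, and its effect on Virasoro operators is to take adjoints. The same argument therefore shows that the functionals $(p^N\psi',\,\cdot\,)$ and $(x^{N/2}\varphi',U^{-1}\,\cdot\,)$ are proportional. From (\ref{Tmean}) and (\ref{conj}) we obtain
\begin{equation}\label{Tequal}
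\frac{\bigl(p^N\psi',(s^2T(s)-\frac c{24})p^N\psi\bigr)}{(\psi',q^N\psi)}=z'(u)^2\,t(z(u))+\tfrac c{12}\{z,u\}.
\end{equation}

\emph{Step 2: comparison of constant terms.} The right side of (\ref{Tequal}) is an even elliptic function of $u$. Its only poles are at the $\omega_a$, with polar parts $\kappa_a(u-\omega_a)^{-2}$. So it equals $\sum_a\kappa_aW(u-\omega_a)$ plus a constant. By (\ref{Wexp}) the functions $W(u-\omega_a)$ have no constant Fourier coefficient. The constant is therefore the coefficient of $s^0$ on the left, which is $D\log A$.

By (\ref{classical}),
\[
z=x+\tfrac14(Dx)\,u^2\left(1+\tfrac1{12}\vartheta(1-2x)u^2+\cdots\right),\qquad\{z,u\}=-\tfrac32u^{-2}+O(u^2).
\]
Taking the coefficient of $u^0$ in the Laurent expansion at $u=0$ gives
\[
D\log\cF+\tfrac23\vartheta(1-2x)\Delta_2=D\log A+E_2\sum_a\kappa_a+\sum_{a\neq2}\kappa_a\wp(\omega_a).
\]
On substituting the values in (\ref{classical}), this becomes $D\log\cF=D\log A+D\log\Lambda$.
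\end{proof}

\section{Untwisted theory: the block on a torus}\label{Storus}

\subsection{Primary states}
The following lemma is used twice.

\begin{lem}\label{lemairy}
Let $I$ be a set of positive integers containing $1$, and let $\mathcal M=\CC[b_r:r\in I]$, with $b_r$ of weight $r$. Suppose given operators
\[
R_r=\partial_r+\sum_{j\geq1}P^{-j}R_{r,j}\qquad(r\in I),
\]
where $R_{r,j}$ raises weights by $j-r$. Assume that each $[R_r,R_{r'}]$ is $P^{-1}$ times a $\CC$-linear combination of the $R$'s.

Then the common kernel of the $R_r$ in $\mathcal M((P^{-1}))$ is spanned by a series $\xi=\sum_{d\geq0}P^{-d}\xi_d$ with $\xi_0=1$ and $\xi_d$ of weight $d$. If $\partial_P-\partial_1$ commutes with every $PR_r$, and $\xi_1=\beta b_1$, then $(\partial_P-\partial_1)(P^\beta\xi)=0$.
\end{lem}

\begin{proof}
Suppose that $\xi_0,\dots,\xi_{d-1}$ have been chosen so that the partial sum $\xi^{<d}$ satisfies $R_r\xi^{<d}=P^{-d}e_r+O(P^{-d-1})$ for all $r$. Then $e_r$ has weight $d-r$. Applying $[R_r,R_{r'}]$ to $\xi^{<d}$ shows that $\partial_re_{r'}=\partial_{r'}e_r$. Hence $\xi_d=-\frac1d\sum_rrb_re_r$ satisfies $\partial_r\xi_d=-e_r$, and the induction continues.

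The leading coefficient of any element of the kernel is killed by all $\partial_r$, so it is a constant. Thus the kernel has dimension $1$. Under the last hypothesis $(\partial_P-\partial_1)\xi$ lies in the kernel. Its value at $b=0$ is $-\beta/P$, so it equals $-\beta\xi/P$.
\end{proof}

\subsection{The torus block}
Let $\widehat E_{r,r'}$ be the coefficient of $u^{r-1}u'^{\,r'-1}$ in $W(u-u')-(u-u')^{-2}$. It is a multiple of the level $1$ Eisenstein series of weight $r+r'$, and it vanishes if $r+r'$ is odd. In particular $\widehat E_{1,1}=E_2$. Mason and Tuite \cite{MT} (see also \cite[Theorem 1]{MM}) solved the standard Zhu recursion for $M$: for $v\in M$,
\begin{equation}\label{MT}
\prod_{n\geq1}(1-q^{2n})\cdot\Tr_FY_F(v,0)q^{2N}=\exp\Bigl(\tfrac12\sum_{r,r'}\widehat E_{r,r'}\partial_r\partial_{r'}\Bigr)v\,\Big|_{b=0}.
\end{equation}

\begin{thm}\label{thmtorus}
There is a unique $\nu^{\tor}\in1+P^{-2}\CC[[P^{-2}]]$ such that, for every $k$, the coefficient of $P^{-2k}$ in $\nu^{\tor}H^{\tor}$ is a quasimodular form of weight $2k$ on $\mathrm{SL}_2(\ZZ)$. We have $H^{\tor}=1+O(P^{-2})$, and $\cZ^{\tor}=P^{\Delta_0}\nu^{\tor}H^{\tor}$ satisfies
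\[
\frac{\partial\cZ^{\tor}}{\partial E_2}=\frac12\frac{\partial^2\cZ^{\tor}}{\partial P^2}.
\]
\end{thm}

\begin{proof}
Apply Lemma \ref{lemairy} to $M$ and the operators $R_r=(T_Q(r)-\delta_{r,1}\Delta_0)/(rP)$, $r\geq1$. Its hypotheses follow from $[T_Q(r),T_Q(r')]=(r-r')T_Q(r+r'-1)$ and $\fd T_Q=0$. We obtain $\xi=1+\Delta_0b_1P^{-1}+\cdots$ with
\[
T_Q(r)\xi=\delta_{r,1}\Delta_0\xi\quad(r\geq1),\qquad(\partial_P-\partial_1)(P^{\Delta_0}\xi)=0.
\]
By (\ref{comm}), $Y_F(\xi,0)$ satisfies the commutation relations (\ref{Odef}). Under (\ref{FV}) it is therefore $\nu^{\tor}\mathcal O$ for a scalar $\nu^{\tor}$. So $\nu^{\tor}H^{\tor}$ is the right side of (\ref{MT}) for $v=\xi$, and $\nu^{\tor}$ is its value at $q=0$.

The term $\xi_d$ contributes a quasimodular form of weight $d$, which vanishes when $d$ is odd. Only $\widehat E_{1,1}$ involves $E_2$. Hence $\partial/\partial E_2$ has the effect of applying $\frac12\partial_1^2$, and on $P^{\Delta_0}\xi$ this equals $\frac12\partial_P^2$. Uniqueness holds because a nonzero constant is not quasimodular of positive weight.
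\end{proof}

\section{A symmetrized Virasoro state}\label{Ssym}
Let $\cG$ be the group of continuous $\CC((P^{-1}))$-linear automorphisms of $M((P^{-1}))$ that preserve weights and satisfy $gv=v+O(P^{-1})$ for $v\in M$. For $g\in\cG$ the series $\log g$ converges and is a derivation.

\begin{lem}\label{lemrigid}
Let $T,T'$ be Virasoro states with the same central charge. There is a unique $g\in\cG$ with $gT=T'$. If $\fd T=\fd T'=0$, then $g$ commutes with $\fd$.
\end{lem}

\begin{proof}
Suppose that $T'-T=P^{2-k}v+O(P^{1-k})$ with $v\in M_k$ and $k\geq2$. For $n\geq0$ the Virasoro relations give $T'(n)T'-T(n)T=O(P^{2-k})$. The coefficient of $P^{3-k}$ on the left is
\[
h(n)v+v(n)h,
\]
so this vanishes. Now $M$ is generated by $h$, subject only to the relations $h(n)h=\delta_{n,1}\mathbf 1$ for $n\geq0$. Hence there is a derivation $\delta$ of $M$ with $\delta h=v$. The automorphism $\exp(P^{1-k}\delta)$ lies in $\cG$, and it carries $T$ to a Virasoro state equal to $T'+O(P^{1-k})$. We repeat this step with increasing $k$. The resulting product converges to the required $g$.

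Next let $\delta$ be a continuous $\CC((P^{-1}))$-linear derivation with $\delta T=0$. Suppose that $\delta h=P^jv+O(P^{j-1})$ with $v\neq0$. As $h$ generates $M$, we have $\delta M\subseteq P^jM[[P^{-1}]]$. Then $\delta T=P^{j+1}v+O(P^j)$, a contradiction. So $\delta=0$. Applying this to the logarithm of an element of $\cG$ fixing $T$ gives uniqueness. Applying it to $g^{-1}\fd g-\fd$ gives the last assertion.
\end{proof}

\begin{prop}\label{propS}
For every $c$ there is a Virasoro state
\[
S=\tfrac12P^2+Ph+\tfrac12b_1^2+\sum_{k\geq3}P^{2-k}\sigma_k
\]
with the following properties:
\begin{enumerate}
\item[(a)] $\sigma_k\in M^+$ for even $k$ and $\sigma_k\in M^-$ for odd $k$. Equivalently, every monomial in $S$ has an even number of derivatives.
\item[(b)] $\fd S=0$.
\item[(c)] $\sigma_k\in\partial M$ for all $k\geq3$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend $\theta$ to $M((P^{-1}))$ by $P\mapsto-P$. Then $\theta$ normalizes $\cG$, and $\theta T_Q=T_{-Q}$. Let $g\in\cG$ carry $T_Q$ to $T_{-Q}$. By uniqueness, $\theta g\theta=g^{-1}$. Put
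\[
\gamma=\exp(\tfrac12\log g),\qquad S=\gamma T_Q.
\]
Then $\theta S=\gamma^{-1}T_{-Q}=\gamma^{-1}gT_Q=S$, which is (a). Since $g$ commutes with $\fd$, so does $\gamma$, and (b) follows. The coefficient of $P^0$ in $S$ lies in $M_2\cap M^+=\CC b_1^2$, and (b) forces it to be $\frac12b_1^2$.

Automorphisms commute with $\partial$, so $S(0)=\gamma T_Q(0)\gamma^{-1}=\partial$. Hence $\sigma_k(0)=0$ for $k\geq3$. Write $h^{(j)}=\partial^jh$. For $v\in M$, skew-symmetry gives
\[
v(0)h=\partial\,\frac{\delta v}{\delta h},\qquad\text{where}\quad\frac{\delta v}{\delta h}=\sum_{j\geq0}(-\partial)^j\frac{\partial v}{\partial h^{(j)}}.
\]
Thus $\delta\sigma_k/\delta h$ is a constant of positive weight, hence zero. If $v$ is a homogeneous polynomial of degree $d>0$, then Euler's identity gives $d\cdot v\equiv h\,\delta v/\delta h\pmod{\partial M}$. Applying this to the homogeneous parts of $\sigma_k$ proves (c).
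\end{proof}

From now on the Virasoro algebra acts on $F$ through $S$. By (c) the isomorphism (\ref{FV}) holds. The adjoint of $h(u)$ is $h(-u)$, so by (a) the adjoint of $Y_F(S,u)$ is $Y_F(S,-u)$. Hence $L_n$ is adjoint to $L_{-n}$, and (\ref{FV}) is an isometry.

\section{$\ZZ_2$-twisted reduction and recursion}\label{Stw}

\subsection{Twisted primary states}
Let $M^{\tw}=\CC[b_1,b_3,b_5,\dots]$, with the field
\[
h^{\tw}(u)=\sum_{r\text{ odd}}\left(u^{r-1}b_r+2r\,u^{-r-1}\partial_r\right).
\]
Its contraction is $G_0(u,u')=(u-u')^{-2}+(u+u')^{-2}$. Define $Y^{\tw}(v,u)$ for $v\in M$ by point splitting, as in Subsection \ref{SSheis}. This is the usual $\theta$-twisted $M$-module, written in a coordinate on the double cover.

\begin{lem}\label{lemxi}
Put $\alpha_a=\kappa_a/2-1/16$. For $1\leq a\leq4$ there is a series $\xi_a=\sum_{d\geq0}P^{-d}\xi_{a,d}$, with $\xi_{a,0}=1$ and $\xi_{a,d}\in M^{\tw}$ of weight $d$, such that
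\begin{enumerate}
\item[(a)] $Y^{\tw}(S,u)\xi_a-\kappa_au^{-2}\xi_a$ contains no negative powers of $u$;
\item[(b)] $(\partial_P-\partial_1)(P^{\alpha_a}\xi_a)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{propS}(a) the field $Y^{\tw}(S,u)$ is even in $u$. Write it as $\sum_{n\text{ even}}S_nu^{-n-2}$. By Wick's theorem, the matrix coefficients of $Y^{\tw}(S,u)Y^{\tw}(S,u')$ are, at each order in $P^{-1}$, rational functions with poles only at $u=0$, $u'=0$ and $u=\pm u'$. Their polar part at $u=u'$ is given by the Virasoro operator product expansion. By evenness the poles $u=u'$ and $u=-u'$ contribute equally to commutators. Thus
\[
[S_m,S_n]=2(m-n)S_{m+n}\qquad(m,n\geq0\text{ even}).
\]
For odd $r$ put $R_r=(S_{r-1}-\delta_{r,1}\kappa_a)/(2rP)$. The term $Ph$ of $S$ contributes $\partial_r$ to $R_r$. The term of order $P^{2-k}$, $k\geq2$, contributes $P^{1-k}$ times an operator raising weights by $k-1-r$. So Lemma \ref{lemairy} applies and gives (a).

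Since $[\partial_1,h^{\tw}(u)]=1$, we have $[\partial_P-\partial_1,Y^{\tw}(S,u)]=Y^{\tw}(\fd S,u)=0$. It remains to find $\xi_{a,1}$. The self-contraction in $\frac12b_1^2$ is $\frac18u^{-2}$. So the coefficient of $P^0$ in $S_0\xi_a=\kappa_a\xi_a$ reads $2\partial_1\xi_{a,1}+\frac18=\kappa_a$. Hence $\xi_{a,1}=\alpha_ab_1$, and (b) follows from Lemma \ref{lemairy}.
\end{proof}

\subsection{$\ZZ_2$-twisted reduction}
We now attach twisted states to the two points $\omega_1=\pi i$ and $\omega_2=0$ of the cylinder that are fixed by $u\mapsto-u$. Put
\begin{gather*}
B=\exp\Bigl(\sum_{n\geq1}\frac{h_{-n}^2}{2n}\Bigr)\in\overline F,\qquad X(u)=\sum_{n\geq1}h_{-n}(e^{nu}+e^{-nu}),\\
G(u,u')=W_0(u-u')+W_0(u+u').
\end{gather*}
Note that $h_nB=h_{-n}B$. For $a,a'\in\{1,2\}$ and odd $r,r'$, define $X_{ar}$ and $C^0_{ar,a'r'}$ by
\begin{align*}
X(\omega_a+u)&=\sum_rX_{ar}u^{r-1},\\
G(\omega_a+u,\omega_{a'}+u')&=\delta_{a,a'}G_0(u,u')+\sum_{r,r'}C^0_{ar,a'r'}u^{r-1}u'^{\,r'-1}.
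\end{align*}
Write $b_{ar}$ for the variables of $M^{\tw}\otimes M^{\tw}$ and $\partial_{ar}$ for the corresponding derivatives. Define
\[
\Phi\colon M^{\tw}\otimes M^{\tw}\to\overline F,\qquad\Phi(f)=\Bigl(\exp\bigl(\tfrac12\textstyle\sum C^0_{ar,a'r'}\partial_{ar}\partial_{a'r'}\bigr)f\Bigr)\Big|_{b_{ar}=X_{ar}}\cdot B.
\]

\begin{prop}[$\ZZ_2$-twisted reduction]\label{propred}
Let $v\in M$, $e\in F$ and $f\in M^{\tw}\otimes M^{\tw}$.
\begin{enumerate}
\item[(a)] The series $(e,Y_F(v,u)\Phi(f))$ is the expansion for $\Re u>0$ of a rational function of $e^u$ whose only poles in $\CC^\times$ are at $\pm1$.
\item[(b)] This function is even in $u$ if every monomial in $v$ has an even number of derivatives.
\item[(c)] Its Laurent expansion at $\omega_a$ is $(e,\Phi(Y^{\tw}(v,u-\omega_a)f))$, where the twisted field acts on the $a$-th tensor factor.
\end{enumerate}
\end{prop}

\begin{proof}
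For $m\in\overline F$ we have
\[
h(u)(mB)=\bigl(X(u)m+X^-(u)m\bigr)B,\qquad X^-(u)=\sum_{n\geq1}e^{-nu}h_n,
\]
and $[X^-(u),X(u')]=G(u,u')$ for $\Re u>|\Re u'|$. Let $v$ and $f$ be monomials. By Wick's theorem, $Y_F(v,u)\Phi(f)$ is $B$ times a sum over all sets of disjoint pairs among the factors of $v$ and $f$. The factors of $v$ sit at $u$, and those of $f$ at $\omega_1$ or $\omega_2$. An unpaired factor contributes the appropriate Taylor coefficient of $X$. A pair contributes the appropriate Taylor coefficient of $G$, after we subtract $(u-u')^{-2}$ if both factors come from $v$, and $G_0$ if both come from $f$ at the same point.

Only finitely many terms of $X$ survive the pairing with $e$. The coefficients of $G$ that occur are rational in $e^u$, with poles only at $e^u=\pm1$. This proves (a). The functions $X$ and $G$ are even in each variable, and $(u-u')^{-2}$ is unchanged when both signs are reversed. So replacing $u$ by $-u$ gives one sign for each derivative in $v$, which proves (b).

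For (c), expand at $\omega_a$. In each pair that involves a factor of $v$, split $G$ into $\delta_{a,a'}G_0$ and its regular part. The $G_0$-terms are exactly the contractions that occur in $Y^{\tw}(v,u-\omega_a)f$, in which the remaining factors of $v$ become the series $\sum_r(u-\omega_a)^{r-1}b_{ar}$. The regular terms, together with the pairs inside $f$, are exactly the contractions in the definition of $\Phi$.
\end{proof}

\begin{cor}\label{corpsi}
Under (\ref{FV}), $\Phi(\xi_1\otimes\xi_2)$ is a scalar multiple of $\psi$, and $\Phi(\xi_4\otimes\xi_3)$ is a scalar multiple of $\psi'$.
\end{cor}

\begin{proof}
Put $\Psi=\Phi(\xi_1\otimes\xi_2)$ and let $e\in F$. By Proposition \ref{propred} and Lemma \ref{lemxi}(a), every coefficient in $P^{-1}$ of
\[
(e,Y_F(S,u)\Psi)-\bigl(\kappa_1W_0(u-\pi i)+\kappa_2W_0(u)\bigr)(e,\Psi)
\]
is a Laurent polynomial in $e^u$ that is even in $u$. Equating the coefficients of $e^{-nu}$ and $e^{nu}$ shows that $\Psi$ satisfies (\ref{psidef}). The second assertion is the same statement with other parameters.
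\end{proof}

\subsection{$\ZZ_2$-twisted recursion}
Define a linear functional on $F\otimes F$ by
\[
[m'\otimes m]=(m'B,\,q^NmB).
\]
The operators $h_n^\pm=h_n\otimes1\pm1\otimes h_n$ are respectively even and odd under the involution that exchanges the two factors. The odd ones give the factor $1+q^n$, as in \cite{MM}.

\begin{prop}[$\ZZ_2$-twisted recursion]\label{proprec}
For $n\geq1$ and $m\in F\otimes F$,
\[
(1-q^n)[h^+_{-n}m]=q^n[h_n^+m],\qquad(1+q^n)[h^-_{-n}m]=-q^n[h^-_nm].
\]
Moreover $[1]=\prod_{n\geq1}(1-q^{2n})^{-1/2}$.
\end{prop}

\begin{proof}
Move $h_{-n}$ through $q^N$ and across the form, and use $h_nB=h_{-n}B$. This gives
\[
[(1\otimes h_{-n})m]=q^n[(h_{-n}\otimes1)m]+q^n[(h_n\otimes1)m],
\]
and likewise with the two factors exchanged. Add and subtract these identities. Finally, $(B,q^NB)=\prod_n\sum_j\binom{2j}{j}4^{-j}q^{2nj}$, which is the stated product.
\end{proof}

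We solve this recursion on four twisted states. For $1\leq a,a'\leq4$ and odd $r,r'$, put
\[
C_{ar,a'r'}=2\binom{r+r'-2}{r-1}W_{r+r'}^{\omega_a-\omega_{a'}}.
\]
Define a linear functional on $(M^{\tw})^{\otimes4}$ by
\begin{equation}\label{wick}
\langle b_{a_1r_1}\cdots b_{a_nr_n}\rangle=\sum_\sigma\prod_{(jl)}C_{a_jr_j,a_lr_l}.
\end{equation}
Here $\sigma$ runs over the involutions of $\{1,\dots,n\}$ without fixed points, and $(jl)$ over the $2$-cycles of $\sigma$. Equivalently, $\langle f\rangle=\exp(\frac12\sum C_{ar,a'r'}\partial_{ar}\partial_{a'r'})f|_{b=0}$.

\begin{cor}\label{corwick}
For $f_1,\dots,f_4\in M^{\tw}$,
\[
\bigl(\Phi(f_4\otimes f_3),\,q^N\Phi(f_1\otimes f_2)\bigr)=\prod_{n\geq1}(1-q^{2n})^{-1/2}\cdot\langle f_1\otimes f_2\otimes f_3\otimes f_4\rangle.
\]
\end{cor}

\begin{proof}
By Proposition \ref{proprec} and induction on the degree, $[m]/[1]$ is a sum over pairings of the factors of the monomial $m$. Two factors $h_{-n}$ contribute
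\[
\frac{nq^{2n}}{1-q^{2n}}\ \text{ if they are on the same side},\qquad\frac{nq^{n}}{1-q^{2n}}\ \text{ if they are on opposite sides}.
\]
Factors with different indices contribute $0$. This rule extends to polynomials in the $X_{ar}$, because only finitely many $h_{-n}$ matter modulo each power of $q$.

By (\ref{Wexp}), the contraction of $X(u)$ with $X(u')$ is
\[
W(u-u')+W(u+u')-G(u,u')
\]
on the same side, and $W(u-u'-\pi i\tau)+W(u+u'-\pi i\tau)$ on opposite sides. We must add to these the contractions $C^0$ in the definition of $\Phi$. Since $\omega_a+\omega_{a'}\equiv\omega_a-\omega_{a'}\pmod\Omega$, the total contraction of $b_{ar}$ with $b_{a'r'}$ is in every case the coefficient of $u^{r-1}u'^{\,r'-1}$ in
\[
W(\omega_a-\omega_{a'}+u-u')+W(\omega_a-\omega_{a'}+u+u')-\delta_{a,a'}G_0(u,u').
\]
This coefficient is $C_{ar,a'r'}$.
\end{proof}

\section{Calculation of the $4$-point block}\label{Scalc}

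\begin{thm}\label{thmformula}
Let $\xi=\xi_1\otimes\xi_2\otimes\xi_3\otimes\xi_4$, and let $\nu(P)$ be the value of $\langle\xi\rangle$ at $q=0$. Then
\[
\nu(P)\,H=\langle\xi\rangle=\sum_{d_1,\dots,d_4\geq0}P^{-d_1-\dots-d_4}\,\langle\xi_{1,d_1}\otimes\cdots\otimes\xi_{4,d_4}\rangle.
\]
\end{thm}

\begin{proof}
By Corollaries \ref{corpsi} and \ref{corwick}, $\prod(1-q^{2n})^{-1/2}\langle\xi\rangle$ is a multiple of $(\psi',q^N\psi)$ by a scalar independent of $q$. Apply Proposition \ref{proppillow}, and find the scalar by setting $q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{Wmod}), $C_{ar,a'r'}$ is quasimodular of weight $r+r'$ on $\Gamma(2)$. So (\ref{wick}) sends a monomial of weight $d$ to a quasimodular form of weight $d$. If $d$ is odd, the monomial has an odd number of factors and is sent to $0$. With Theorem \ref{thmformula} this proves the existence of $\nu$ and the $Z_k$. Uniqueness follows as in Theorem \ref{thmtorus}.

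Again by (\ref{Wmod}), the derivative of $C_{ar,a'r'}$ with respect to $E_2$ is $2$ if $r=r'=1$ and $0$ otherwise, whatever $a$ and $a'$ may be. Therefore
\[
\frac{\partial}{\partial E_2}\langle f\rangle=\Bigl\langle\Bigl(\sum_a\partial_{a1}\Bigr)^2f\Bigr\rangle
\]
for every $f$. We have $\alpha=\sum_a\alpha_a$. So Lemma \ref{lemxi}(b) shows that $\sum_a\partial_{a1}$ acts on $P^\alpha\xi$ as $\partial_P$. Since these two operators commute, (\ref{heat}) follows.
\end{proof}

\begin{rmk}
Lemma \ref{lemxi}(b) gives $\xi_{a,2}=\frac12\alpha_a(\alpha_a-1)b_1^2$. Hence
\[
Z_1=\alpha(\alpha-1)E_2+2\sum_{a<a'}\alpha_a\alpha_{a'}\,\wp(\omega_a-\omega_{a'}).
\]
The coefficient of $q$ in $Z_1$ is $16(\Delta_2-\Delta_1)(\Delta_3-\Delta_4)$. This agrees with the term $(\kappa_2-\kappa_1)(\kappa_3-\kappa_4)q/2\Delta$ of $(\psi',q^N\psi)$. When all $\kappa_a$ equal $\kappa$, inverting the Gram matrix at level $2$ gives $\frac12+(4\kappa^2-3\kappa+\frac5{16})\Delta^{-1}+O(\Delta^{-2})$ for the coefficient of $q^2$ in $(\psi',q^N\psi)$. This agrees with $\alpha(\alpha-1)=(2\kappa-\frac14)(2\kappa-\frac54)$.
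\end{rmk}

We finish with two consequences. For the first, let $c=1+6(\beta+\beta^{-1})^2$ with $\beta^2\notin\mathbf Q$, and put $\Delta_{m,n}=\frac{c-1}{24}-\frac14(m\beta+n\beta^{-1})^2$ for $m,n\geq1$. We use the following known fact \cite{Za1}. The coefficients of $\cF$ have at most simple poles in $\Delta$, located at the $\Delta_{m,n}$, and
\[
\Res_{\Delta=\Delta_{m,n}}\cF=R_{m,n}\,\cF\big|_{\Delta=\Delta_{m,n}+mn}
\]
for constants $R_{m,n}$ independent of $x$. (The product formula for the norm that enters $R_{m,n}$ is proved in \cite{Y}.)

\begin{cor}[Zamolodchikov's elliptic recursion]\label{correc}
For such $c$,
\[
H(\Delta,q)=1+\sum_{m,n\geq1}\frac{(16q)^{mn}R_{m,n}}{\Delta-\Delta_{m,n}}\,H(\Delta_{m,n}+mn,q).
\]
\end{cor}

\begin{proof}
Each coefficient of $H$ is a rational function of $\Delta$. By (\ref{Hdef}) its polar parts are the ones displayed. By Theorem \ref{main}, $H$ tends to $1$ coefficientwise as $\Delta\to\infty$.
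\end{proof}

\begin{cor}[Crossing]\label{corcross}
Let $\cZ^*$ be obtained from $\cZ$ by exchanging $\Delta_1$ and $\Delta_3$. Then, coefficient by coefficient in $P^{-1}$,
\[
\cZ^*(\tau P,-1/\tau)=\tau^\alpha\exp\Bigl(-\frac1{2\pi i\tau}\,\partial_P^2\Bigr)\cZ(P,\tau).
\]
\end{cor}

\begin{proof}
Multiplication by $\tau$ carries the lattice for $-1/\tau$ to $\Omega$. It exchanges the classes of $\omega_1$ and $\omega_3$ and fixes the other two. Also $E_2(-1/\tau)=\tau^2\bigl(E_2(\tau)-\frac1{2\pi i\tau}\bigr)$. By Theorem \ref{thmformula}, $Z_k^*(-1/\tau)$ is therefore $\tau^{2k}$ times the result of replacing $E_2$ by $E_2-\frac1{2\pi i\tau}$ in $Z_k(\tau)$. By (\ref{heat}), this replacement is effected by the stated operator.
\end{proof}

Up to an elementary factor, the right side in Corollary \ref{corcross} is the stationary phase expansion of the Fourier transform of $q^{P^2/2}\cZ$ with respect to $P$.

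\end{document}
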